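# A prime number theorem for smooth skew products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kanigowski, Lemańczyk and Radziwiłł proved a prime number theorem for uniquely ergodic analytic skew products on $\mathbb T^2$, and asked whether it holds for $C^\infty$ skew products. We prove that it does. Finitely many derivatives suffice, the base and fibre may be tori of any dimension, and the cocycle may lie in any homotopy class. We also describe prime orbits without assuming ergodicity, and prove Möbius disjointness with a saving of any power of the logarithm.

## 1. Introduction

Let $\mathbb X=\mathbb T^d\times\mathbb T^{d'}$ and
$$T(x,y)=(x+\alpha,\ y+g(x)),\qquad \alpha\in\mathbb T^d,\quad g:\mathbb T^d\to\mathbb T^{d'}.$$
We study the orbit of *every* point at prime times.

**Previous results.** Vinogradov treated rotations, and Green and Tao [GT2] treated nilsystems. Beyond these, the best result I know of is due to Kanigowski, Lemańczyk and Radziwiłł [KLR]. They prove that all prime orbits equidistribute when $d=d'=1$, $g$ is a real-valued analytic function of mean zero, and $T$ is uniquely ergodic. They show that this can fail for continuous $g$. In their introduction they:

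* state the $C^\infty$ case as an open question;
* remark that finite smoothness is accessible for special $\alpha$ under the Generalized Riemann Hypothesis, while general $\alpha$ is unclear even conditionally;
* announce density of prime orbits for minimal analytic $T$;
* ask whether the prime averages converge everywhere without any assumption on $T$.

For $d=d'=1$, Möbius disjointness was proved in increasing generality, starting with Liu–Sarnak [LS] and Wang [W], and reaching $C^{1+\epsilon}$ cocycles with de Faveri [F]. Savings of arbitrary powers of $\log N$ are known for special frequencies; see [HLM] and its references.

**New results.** For every $d\ge1$ there is an integer $r=r(d)$ such that the following two theorems hold for every $\alpha$, every $d'$ and every $g$ of class $C^r$.

**Theorem 1.**

(a) *For each $w\in\mathbb X$ there is $q_0\ge1$ such that, for all $f\in C(\mathbb X)$,*
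$$\sum_{p\le N}f(T^pw)\log p=\frac{q_0}{\varphi(q_0)}\sum_{n\le N,\ (n,q_0)=1}f(T^nw)+o(N).$$

(b) *If $T$ is uniquely ergodic, then $\frac1N\sum_{p\le N}f(T^pw)\log p\to\int_{\mathbb X}f$ uniformly in $w$, for all $f\in C(\mathbb X)$.*

(c) *If $T$ is minimal, every orbit visits every nonempty open set along a set of primes of positive lower relative density.*

(d) *For Furstenberg's analytic, minimal, non-ergodic skew product on $\mathbb T^2$, the prime averages diverge for some $f$ and $w$.*

Write $e(t)=e^{2\pi it}$, and let $c_q(n)=\sum_{(a,q)=1}e(an/q)$ be the Ramanujan sum.

**Theorem 2.** *Let $f$ be a trigonometric polynomial and $A>0$. Uniformly in $\alpha$, $w$ and $1\le Z\le\log^AN$,*
$$\sum_{n\le N}\Lambda(n)f(T^nw)=\sum_{q\le Z}\frac{\mu(q)}{\varphi(q)}\sum_{n\le N}c_q(n)f(T^nw)+O\big(NZ^{-1/(8d+24)}\big),$$
$$\sum_{n\le N}\mu(n)f(T^nw)\ll N\log^{-A}N.$$

All results are unconditional. The implied constants are ineffective, and I do not determine the least admissible $r(d)$.

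**Method.** The starting idea comes from Kanigowski's paper on Kochergin flows [K], and appears also in [KLR]. Along near-returns of the rotation, one replaces a Birkhoff sum by a Taylor polynomial, and then uses estimates for polynomial phases in short intervals.

Here the expansion is made on the whole lattice of near-returns. We then prove an inverse theorem for bilinear sums that is *relative* to the sparse set of return times (Proposition 6). This removes the need for analyticity. Testing bilinear sums on small grids in Bohr sets follows Green and Tao [GT1], and the factorization of $\alpha$ in §5 is an abelian form of their factorization theorem [GT3]. The obstruction $n^{i\tau}$ appears as in Matomäki and Shao [MS]. The remaining obstructions are characters of large conductor, which we eliminate using the cocycle identity.

## 2. Notation and quoted results

We write $\|t\|$ for the distance to $\mathbb Z$, $|\cdot|$ for the sup norm of a vector, $d_2$ for the divisor function and $\mathbb E$ for an average.

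For a $C^r$ map $\gamma:\mathbb T^d\to S^1$ put $F_x(n)=\prod_{0\le j<n}\gamma(x+j\alpha)$. Then
$$F_x(n+h)=F_x(n)F_{x+n\alpha}(h).\tag{1}$$
If $f(x,y)=e(a\cdot x+b\cdot y)$ and $\gamma=\gamma_f:=e(a\cdot\alpha+b\cdot g)$, then $f(T^n(x,y))=f(x,y)F_x(n)$. So it suffices to prove Theorem 2 for $F_x(n)$.

Write $\gamma(x)=e(v_0\cdot x+g_0(x))$, with $v_0\in\mathbb Z^d$ and $g_0$ real and periodic. Implied constants may depend on $d$, on fixed exponents such as $A$, and on a bound for $|v_0|+\|g_0\|_{C^r}$. They never depend on $\alpha$ or $x$. We always have $r\ge d+2$.

**(Q1)** [MS, Theorem 1.4]. For every real polynomial $p$ of degree at most $s$,
$$\sum_{X<k\le X+X^{0.7}}\mu(k)e(p(k))\ll_{s,A}X^{0.7}\log^{-A}X.$$
Subdividing and Taylor expanding gives the following. If $J\subset[X,2X]$ is an interval, $|J|\ge X^{3/4}$ and $|\tau|\le X^C$, then uniformly in $\xi$,
$$\sum_{k\in J}\mu(k)e(\tau\log k+\xi k)\ll_{A,C}|J|\log^{-A}X.\tag{2}$$

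**(Q2)** [GT4, §2]. Let $p=\sum p_{\mathbf i}x^{\mathbf i}$ be a real polynomial on the integer box $\prod[1,N_i]$, and let $0<\delta<1/2$. Suppose that all $N_i\ge\delta^{-C}$, where $C$ is large in terms of the degree and dimension.

1. If $|\mathbb E\,e(p)|\ge\delta$, there is $1\le q\le\delta^{-C}$ with $\|qp_{\mathbf i}\|\le\delta^{-C}\mathbf N^{-\mathbf i}$ for all $\mathbf i\ne0$.
2. If $\|p\|\le\zeta<\delta/10$ on a proportion $\delta$ of the box, the same holds with the bound $\zeta\delta^{-C}\mathbf N^{-\mathbf i}$.

**(Q3)** Vinogradov's bound [IK, Ch. 13]. If $|\xi-a/q|\le q^{-2}$, $(a,q)=1$ and $|a_m|,|b_k|\le1$, then
$$\sum_{m\le M,\,k\le K}a_mb_ke(\xi mk)\ll MK\Big(\frac1M+\frac1K+\frac1q+\frac q{MK}\Big)^{1/2}\log 2q.$$

**(Q4)** Van der Corput's test [T, Ch. 5]. If $i\ge2$ and $|\phi^{(i)}|\asymp\lambda$ on an interval of length $O(N)$, then the sum of $e(\phi(n))$ over that interval is
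$$\ll N\lambda^{1/(2^i-2)}+N^{1-2^{2-i}}\lambda^{-1/(2^i-2)}.$$

**(Q5)** The Remez inequality [BG]. If a real polynomial of degree at most $s$ has largest coefficient of size $\asymp1$, then $\{|p|\le\zeta\}$ has measure $O(\zeta^{1/s})$ in any fixed cube.

We also use Vaughan's identities, the Siegel–Walfisz theorem, Weil's bound, and the basic theorems on successive minima.

## 3. Consequences of the cocycle identity

**Lemma 1.** *Let $G$ take values in a Hilbert space and be supported on $X$ consecutive nonnegative integers. For $1\le H\le X$ and $\xi_0\in\mathbb R$,*
$$\Big\|\sum_nG(n)F_x(n)e(\xi_0n)\Big\|^2\ll\frac XH\sum_n\|G(n)\|^2+XH^{d+1}\max_{1\le h\le H}\sup_\xi\Big|\sum_n\langle G(n+h),G(n)\rangle e(\xi n)\Big|.$$

*Proof.* Apply van der Corput's differencing inequality. By (1), $F_x(n+h)\overline{F_x(n)}=F_{x+n\alpha}(h)$. The function $x\mapsto F_x(h)$ has $C^{d+1}$ norm $O(h^{d+1})$, so its Fourier coefficients have absolute sum $O(h^{d+1})$. Insert its Fourier series. ∎

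**Lemma 2.** *For $1\le Z\le N^{1/10}$ and $X\le N$,*
$$\sum_{Z\le q<2Z}\frac1q\Big|\sum_{n\le X}c_q(n)F_x(n)\Big|\ll NZ^{-1/(4d+12)}.$$

*Proof.* We may assume $X\ge Z^7$, as otherwise the trivial bound suffices. The left side equals $\sum_{n\le X}G(n)F_x(n)$, where $G=\sum b_qc_q/q$ with $|b_q|=1$. Write
$$G(n+h)\overline{G(n)}=\sum_\zeta A_h(\zeta)e(\zeta n).$$
The frequencies $\zeta$ have denominators at most $4Z^2$, so they are $\gg Z^{-4}$ apart. Also $\sum_\zeta|A_h(\zeta)|\ll Z^2$ and $A_0(0)\ll1$. Hence $\sum_{n\le X}|G(n)|^2\ll X+Z^6\ll X$.

Let $h\ge1$. We have $c_q(n)=\sum_{u\mid q}\mu(q/u)u1_{u\mid n}$. The mean of $uu'1_{u\mid n+h}1_{u'\mid n}$ is $(u,u')1_{(u,u')\mid h}\le h$. So every Fourier coefficient of $c_q(n+h)c_{q'}(n)$ is at most $hd_2(q)d_2(q')$.

The coefficient at $\zeta$ vanishes unless $q'$ divides $q$ times the denominator of $\zeta$. The divisor bound therefore gives $A_h(\zeta)\ll hZ^{-1/2}$. Thus
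$$\sum_{n\le X-h}G(n+h)\overline{G(n)}e(\xi n)\ll XhZ^{-1/2}+Z^6.$$
Apply Lemma 1 with $H=\lfloor Z^{1/(2d+6)}\rfloor$. ∎

**Lemma 3.** *Let $\chi$ be a Dirichlet character mod $Q$ of conductor $\mathfrak f$. Let $G:\mathbb Z/Q\to\mathbb C$ satisfy $|G|\le1$ and $G(un)=\chi(u)G(n)$ for all units $u$. Then, for $h\ge1$ and $a\in\mathbb Z$,*
$$\mathbb E_n\,G(n+h)\overline{G(n)}e(an/Q)\ll h\,\mathfrak f^{-1/13}.$$

*Proof.* Lift $G$ to $\prod_{p\mid Q}\mathbb Z_p$. Factor $\chi=\prod\chi_p$, and extend $\chi_p$ to $\mathbb Q_p^\times$ by $\chi_p(p)=1$. Almost everywhere, $G(n)$ is $\prod\chi_p(n_p)$ times a 1-bounded function of the valuations of $n$. So the average is at most $\prod_pS_p$ in modulus, where
$$S_p=\sum_{v,v'\ge0}\Big|\int_{v_p(n)=v,\ v_p(n+h)=v'}\chi_p\Big(\frac{n+h}n\Big)\psi_p(n)\,dn\Big|\le1$$
and $\psi_p$ is an additive character of $\mathbb Z_p$.

Let $j=v_p(\mathfrak f)\ge1$ and $i=v_p(h)$. It suffices to show that $S_p\ll p^{i-j/12}$, since the product of the implied constants over $p\mid\mathfrak f$ is $\mathfrak f^{o(1)}$. We may assume $i<j/12$.

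If $j=1$, then $p\nmid h$. The terms with $(v,v')\ne(0,0)$ contribute at most $2/p$. The remaining term vanishes unless $\psi_p$ is trivial on $p\mathbb Z_p$, in which case it is $O(p^{-1/2})$ by Weil's bound.

Let $j\ge2$, $b=\lfloor j/12\rfloor$ and $\lambda=\lceil j/2\rceil+b$. The terms with $\max(v,v')>b$ contribute at most $2p^{-j/12}$. Let $e_p$ be the standard character of $\mathbb Q_p/\mathbb Z_p$. There are a unit $\beta$ and some $\beta'\in\mathbb Q_p$ with
$$\chi_p(1+z)=e_p(\beta z/p^j)\quad(z\in p^{\lceil j/2\rceil}\mathbb Z_p),\qquad\psi_p(n)=e_p(\beta'n/p^j).$$
In the terms with $v,v'\le b$, average over translations of $n$ by $p^\lambda\mathbb Z_p$. These preserve both valuations. Only those $n$ survive for which
$$\frac{\beta h}{n(n+h)}\in\beta'+p^{j-\lambda}\mathbb Z_p.$$
For any two survivors, $(n_1-n_2)(n_1+n_2+h)$ has valuation at least $j-\lambda-i\ge j/6$. One of the two factors then has valuation at least $j/12$. So the survivors have measure at most $2p^{-j/12}$. ∎

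**Proposition 4.** *Fix $c,A>0$. Let $q\mid Q$, $K^c\le q\le Q\le K^{1/100}$ and $|\tau|\le K^{120}$. Let $\Psi$ be a $Q$-periodic function of the form*
$$\Psi(jq+h)=s_jF_x(h)e(\xi h)\qquad(0\le h<q),\quad|s_j|\le1.$$
*Let $I$ and $J\subset(K,2K]$ be intervals of integers with $|I|\ge Q$ and $|J|\ge K^{9/10}$. Then, for $|a_m|\le1$,*
$$\sum_{m\in I,\,k\in J}a_m\mu(k)e(\tau\log k)\Psi(mk)\ll|I||J|\log^{-A}K.$$

*Proof.* On $\mathbb Z/Q$ define
$$a(n)=\frac Q{|I|}\sum_{m\in I,\ m\equiv n}a_m,\qquad b(n)=\frac Q{|J|}\sum_{k\in J,\ k\equiv n}\mu(k)e(\tau\log k).$$
Both are bounded by 2. For a function $G$ on $\mathbb Z/Q$, put $G_\chi(n)=\mathbb E_{u\in(\mathbb Z/Q)^\times}\bar\chi(u)G(un)$. These are orthogonal projections which sum to the identity and do not increase the sup norm.

Using the substitutions $(m,k)\mapsto(um,u'k)$ with $u,u'$ units, our sum divided by $|I||J|$ equals
$$\sum_\chi\mathbb E_{m,k\bmod Q}\,a_\chi(m)b_\chi(k)\Psi_{\bar\chi}(mk).\tag{3}$$
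Put $Z=\log^BK$, with $B$ large.

*Conductors greater than $Z$.* Let $G=\overline{\Psi_{\bar\chi}}$. By Cauchy–Schwarz,
$$\|G\|_2^4=|\mathbb E\,\Psi G|^2\le\mathbb E_{j\bmod Q/q}\big|\mathbb E_{0\le n<q}G(jq+n)F_x(n)e(\xi n)\big|^2.$$
Apply Lemma 1 to the vectors $(G(jq+n))_j$, $0\le n<q$. The correlations that arise are
$$q\,\mathbb E_{n\bmod Q}G(n+h)\overline{G(n)}u(n),$$
where $u$ is $q$-periodic and $u(n)=e(\xi'n)1_{n<q-h}$ on $[0,q)$. The Fourier coefficients of $u$ have absolute sum $O(\log K)$. By Lemma 3, with $H=\lfloor Z^{1/(13d+39)}\rfloor\le q$,
$$\|G\|_2^4\ll H^{-1}+H^{d+2}Z^{-1/13}\log K\ll H^{-1}\log K.$$

The distribution of $mk$ has density at most $d_2((n,Q))$ with respect to uniform measure. The mean square of this bound is $\sum_{u,u'\mid Q}[u,u']^{-1}\ll\log^3K$. Hence $\mathbb E|G(mk)|^2\ll\|G\|_2\log^2K$.

Since $\sum_\chi\|a_\chi\|_2\|b_\chi\|_2\le4$, these characters contribute $O(H^{-1/8}\log^2K)$ to (3). This is acceptable if $B$ is large.

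*Conductors at most $Z$.* There are at most $Z^2$ such characters. It suffices to show that
$$\|b_\chi\|_2^2=\frac1{|J|}\sum_{k\in J}\mu(k)e(\tau\log k)\overline{b_\chi(k)}$$
is $O(\log^{-A'}K)$ for every $A'$.

Write $k=uk'$ with $u\mid Q^\infty$ and $(k',Q)=1$, so that $b_\chi(k)=b_\chi(u)\chi(k')$. If $\chi^*$ is the primitive character inducing $\chi$, then $\mu\chi=(\mu\chi^*)*(\chi^*1_{\,\cdot\mid Q^\infty})$. Therefore
$$|J|\,\|b_\chi\|_2^2\ll\sum_{u\mid Q^\infty,\ u\le2K}d_2(u)\Big|\sum_{k:\ uk\in J}\mu(k)\overline{\chi^*(k)}e(\tau\log k)\Big|.$$
For $u\le K^{1/2}$, expand $\chi^*$ in additive characters and use (2). These terms total $O(|J|\log^{-A'}K)$ for every $A'$.

For $u>K^{1/2}$, the inner sum is $O(K^{1/2})$. The number of $u$ is at most
$$(2K)^{1/10}\prod_{p\mid Q}(1-p^{-1/10})^{-1}\ll K^{1/10}Q.$$
These terms total $O(K^{7/10})$, which is acceptable. ∎

## 4. An inverse theorem on the lattice of returns

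### Parameters

Fix $0<\rho\le1/100$. Choose $\eta>0$ sufficiently small in terms of $d,\rho$, and put $s=\lceil5/\eta\rceil$. Then choose $\sigma>0$ sufficiently small in terms of $d,\eta$. Let $N=MK$ be large, with $M,K\ge N^{1/20}$, and set
$$R=N^\rho,\qquad L=\lfloor N^\eta\rfloor,\qquad\varepsilon=1/L,\qquad\delta=N^{-\sigma}.$$

**Exponents in $\varepsilon^{O(1)}$ depend only on $d$. Exponents in $\delta^{O(1)}$ may also depend on $s$.**

We write $X\lesssim Y$ for $|X|\le\delta^{-O(1)}Y$. A quantity is *negligible* if it is $O(\varepsilon^{-O(1)}R^{-1/9})$. By the order of our choices, negligible quantities are smaller than every power $\varepsilon^{O(1)}$ that occurs. Likewise, every $\delta^{-O(1)}$ that occurs is at most $\varepsilon^{-1/2}$.

Let $0\le D\le d$. In this section $\theta\in\mathbb R^D$ is *$R$-irrational*, meaning that
$$\|j\cdot\theta\|\ge R/N\qquad\text{for all }j\in\mathbb Z^D,\ 0<|j|\le R.$$
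For $D=0$ the condition is vacuous.

**Lemma 5.** *If $|a_m|,|b_k|\le1$, $0<|j|\le R^{1/4}$ and $Q\le R^{1/4}$ is a positive integer, then*
$$\sum_{m\le3M,\,k\le3K}a_mb_k\,e(mk\,j\cdot\theta/Q)\ll NR^{-1/9}.$$

*Proof.* By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le NR^{-1/4}$ and $|qj\cdot\theta/Q-a|\le R^{1/4}/N$. Then $\|qj\cdot\theta\|\le R^{1/2}/N$, so $q>R^{1/4}$ by irrationality. Apply (Q3). ∎

Let $n\le4d$ and $Q\le L$. Call a function on $\mathbb R^n/Q\mathbb Z^n$ *tame* if its derivatives of order at most $4d+2$ are $O(\varepsilon^{-O(1)})$. Its Fourier coefficients then have absolute sum $O(\varepsilon^{-O(1)})$, and those with $|j|>R^{1/4}$ have negligible sum. So Lemma 5 lets us replace a tame function of $mk\theta$ by its mean in a bilinear sum. The error is $N$ times a negligible quantity.

### The lattice

Write points of $\mathbb R\times\mathbb R^D$ as $(t,y)$, and put
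$$z(n,l)=(n/N,\ n\theta-l),\qquad\mathcal L=z(\mathbb Z\times\mathbb Z^D).$$
This lattice has covolume $1/N$. Its dual consists of the vectors $(N(i-j\cdot\theta),j)$ with $i,j$ integral, and each nonzero one has norm at least $R$. By transference, $\mathcal L$ has $D+1$ independent vectors of length $O(1/R)$.

Let $\mathcal C=[-\varepsilon^4,\varepsilon^4]\times[-\varepsilon^3,\varepsilon^3]^D$. Take a basis $e_0,\dots,e_D$ of $\mathcal L$ reduced with respect to $\mathcal C$. By Minkowski's second theorem there are integers $N_i$ with
$$\mathcal C\subset\Big\{\sum x_ie_i:\ x_i\in[-N_i,N_i]\Big\},\qquad\prod N_i\asymp N\operatorname{vol}\mathcal C,\qquad N_i\gg R\varepsilon^4.\tag{4}$$

Call a polynomial $P$ on $\mathbb R^{1+D}$ *rational* if $QP(z(n,l))\in\mathbb Z[n,l]$ for some positive integer $Q\lesssim1$.

**Proposition 6.** *Let $B$ be the cube of radius $\varepsilon$ about $z_0=(t_0,y_0)$, where $1/2\le t_0\le5$. Let $\psi$ be smooth and supported in $B$, with $0\le\psi\le1$ and derivatives of order $j$ of size $O_j(\varepsilon^{-j})$. Let $P$ be any real polynomial of degree at most $s$, and put*
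$$W(n)=\sum_{l\in\mathbb Z^D}\psi(z(n,l))\,e(P(z(n,l))).$$
*Suppose that, for some $|a_m|,|b_k|\le1$,*
$$\Big|\sum_{M<m\le2M,\ K<k\le2K}a_mb_kW(mk)\Big|\ge\delta\varepsilon^{D+1}N.$$
*Then*
$$P=\tau\operatorname{Log}(t)+P_{\rm rat}+E+\text{constant}.$$
*Here $\operatorname{Log}$ is the degree $s$ Taylor polynomial of $\log$ at $t_0$, $\tau\lesssim\varepsilon^{-s-1}$, $P_{\rm rat}$ is rational, and $E$ is a polynomial of degree at most $s$ with $\sup_B|E|\lesssim1$.*

*Proof.* **Step 1: averaging over grids.** Cut the two ranges into intervals of lengths $\varepsilon M$ and $\varepsilon K$. Only $O(1/\varepsilon)$ pairs of intervals contribute. We may thus assume that $a,b$ are supported on $[m_0,m_0+\varepsilon M]$ and $[k_0,k_0+\varepsilon K]$, that $m_0k_0/N=t_0+O(\varepsilon)$, and that the sum is $\gg\delta\varepsilon^{D+2}N$.

Choose integers $m,k,u,v$ independently and uniformly, subject to
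$$|m-m_0|\le\varepsilon M,\quad|k-k_0|\le\varepsilon K,\quad1\le u\le U:=\varepsilon^2M,\quad1\le v\le V:=\varepsilon^2K.$$
We use the following principle.

> $(*)$ Consider a tame function of some of $mk\theta,uk\theta,mv\theta,uv\theta\in\mathbb T^D$. Multiply it by bounded functions of single variables, and by bounded functions of those pairs among $(m,k),(u,k),(m,v),(u,v)$ whose products it does not involve. In the expectation, the tame function may be replaced by its integral, with negligible error.

Indeed, a nonzero Fourier mode involves one of the four products. Fix the other two variables. Every other factor then depends on at most one free variable, so Lemma 5 applies.

Let $\kappa_0,\kappa_1,\kappa_2\ge0$ be rescalings of a fixed smooth bump, each of integral 1 on $\mathbb T^D$. They are supported within $5\varepsilon$ of $y_0$, within $\varepsilon^2$ of $0$, and within $\varepsilon^3$ of $0$, respectively. We arrange that $\kappa_0\gg\varepsilon^{-D}$ within $4\varepsilon$ of $y_0$. Put
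$$\omega=\kappa_1(uk\theta)\kappa_1(mv\theta)\kappa_2(uv\theta),\qquad\mathcal A(m,k)=a_mb_kW(mk).$$
For $1\le i,j\le L$ we claim that
$$\mathbb E\,\omega\,\mathcal A(m+iu,k+jv)=\mathbb E\,\mathcal A(m,k)+\text{negligible}.\tag{5}$$
Substitute $m'=m+iu$ and $k'=k+jv$. The translated ranges still contain the support of $\mathcal A$. The weight becomes
$$\kappa_1(uk'\theta-juv\theta)\,\kappa_1(m'v\theta-iuv\theta)\,\kappa_2(uv\theta).$$
This is a tame function of $(uk'\theta,m'v\theta,uv\theta)$ with integral 1, so $(*)$ proves (5).

The right side of (5) is $\gg\delta\varepsilon^D$ in modulus. If $\omega\,\mathcal A(m+iu,k+jv)\ne0$, then $mk\theta$ lies within $4\varepsilon$ of $y_0$.

Measure sets of quadruples using the density $\Omega=\kappa_0(mk\theta)\omega$. The total mass is $1+o(1)$ by $(*)$. Averaging (5) over $i,j$, we find a set $\mathcal G\subset\{\Omega\neq0\}$ of mass $\gg\delta$ on which
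$$|\mathbb E_{i,j\le L}\,\mathcal A(m+iu,k+jv)|\gg\delta.\tag{6}$$

When $\Omega\ne0$, let $\mathbf z,\mathbf a,\mathbf b,\mathbf c$ be the points $z(n,l)$ with $n=mk,uk,mv,uv$ whose $y$-coordinates are nearest to $y_0,0,0,0$. Then
$$|\mathbf z-z_0|\ll\varepsilon,\qquad|\mathbf a|,|\mathbf b|\ll\varepsilon^2,\qquad\mathbf c\in\mathcal C.$$
Normalize them by $\tilde{\mathbf a}=\varepsilon^{-2}\mathbf a$ and $\tilde{\mathbf c}=(\varepsilon^{-4}\mathbf c_t,\varepsilon^{-3}\mathbf c_y)$.

**Step 2: non-concentration.** Every set of quadruples of mass at least $\delta^{O(1)}$ has the following two properties.

* **(N1)** On this set, $\mathbf c$ takes at least $\delta^{O(1)}N\operatorname{vol}\mathcal C$ values.
* **(N2)** If $p$ has degree at most $s$ and $|p(\tilde{\mathbf a},\tilde{\mathbf c})|\le\zeta_0$ on this set, then all coefficients of $p$ are $\lesssim\zeta_0$.

For (N1), let $S$ be a set of integers. By $(*)$ and the divisor bound, the mass of $\{uv\in S\}$ is, up to a negligible error,
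$$\mathbb E\,\kappa_2(uv\theta)1_S(uv)\ll\frac{N^{o(1)}|S|}{\varepsilon^{3D+4}N}.$$
This proves (N1).

For (N2), scale $p$ so that its largest coefficient has modulus 1. Put
$$X=(u/U,\ \tilde{\mathbf a}_y,\ v/V,\ \tilde{\mathbf c}_y)\in[-1,1]^{2D+2}.$$
We have $\tilde{\mathbf a}_t=(k_0/K)(u/U)+O(\varepsilon)$ and $\tilde{\mathbf c}_t=(u/U)(v/V)$. This substitution sends distinct monomials to distinct monomials. Hence $p(\tilde{\mathbf a},\tilde{\mathbf c})=p^*(X)+O(\varepsilon)$, where $p^*$ has degree at most $2s$ and largest coefficient of size $\asymp1$.

Let $\varepsilon\le\zeta\le1$. The event that $X$ lies in a given cube of side $\zeta$ has mass $O(\zeta^{2D+2})$. To see this, majorize the conditions on $uk\theta$ and $uv\theta$ by smooth bumps and apply $(*)$.

Now cover $[-1,1]^{2D+2}$ by a grid of such cubes. On each cube that contains a value of $X$ with $|p|\le\zeta$, we have $p^*=O(\zeta)$ throughout. By (Q5), the event $|p|\le\zeta$ has mass $O(\zeta^{1/(2s)})$. Taking $\zeta$ to be a large power of $\delta$ proves (N2).

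**Step 3: Weyl's inequality on a grid.** Fix a quadruple in $\mathcal G$, and put
$$\mathbf z_{ij}=\mathbf z+i\mathbf a+j\mathbf b+ij\mathbf c.$$
This point is within $O(\varepsilon)$ of $z_0$ for all real $i,j=O(L)$. For integers $1\le i,j\le L$,
$$W((m+iu)(k+jv))=\psi(\mathbf z_{ij})e(P(\mathbf z_{ij})).$$

As a function of $(\varepsilon i,\varepsilon j)$, the factor $\psi(\mathbf z_{ij})$ has bounded derivatives. We remove it from (6) by Fourier expansion. Two applications of Cauchy–Schwarz then give
$$\big|\mathbb E_{i,i',j,j'\le L}\,e\big(P(\mathbf z_{ij})-P(\mathbf z_{i'j})-P(\mathbf z_{ij'})+P(\mathbf z_{i'j'})\big)\big|\gg\delta^4.$$
By (Q2)(1) there is a positive integer $q\lesssim1$ with
$$\big\|q\,[i^{\nu_1}j^{\nu_2}]P(\mathbf z_{ij})\big\|\lesssim\varepsilon^{\nu_1+\nu_2}\qquad(\nu_1,\nu_2\ge1).\tag{7}$$
Here the brackets extract a coefficient. Shrink $\mathcal G$ to a set of mass at least $\delta^{O(1)}$ on which $q$ is constant.

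**Step 4: lowering the degree.** We show by downward induction on $\nu$ that
$$P=\tau\operatorname{Log}+P_{\rm rat}+E+P_\nu,\qquad\deg P_\nu\le\nu,$$
with $\tau,P_{\rm rat},E$ as in the statement. The case $\nu=s$ is trivial, and $\nu=0$ is the proposition. Assume the assertion for some $\nu\ge1$.

For real $i,j\in[0,L]$, the $t$-coordinate of $\mathbf z_{ij}$ is $(m+iu)(k+jv)/N$. Since $\tau\varepsilon^{s+1}\lesssim1$, the polynomial $p(i,j)=(\tau\operatorname{Log}+E)(\mathbf z_{ij})$ is a function of $i$ plus a function of $j$, up to an error $\lesssim1$. Thus
$$p(i,j)-p(i,0)-p(0,j)+p(0,0)\lesssim1\quad\text{on }[0,L]^2,$$
and the mixed coefficients of $p$ are $\lesssim\varepsilon^{\nu_1+\nu_2}$. The coefficients of $P_{\rm rat}(\mathbf z_{ij})$ have a fixed denominator $\lesssim1$. So, after enlarging $q$, (7) holds with $P_\nu$ in place of $P$.

Let $P^*$ be the homogeneous part of $P_\nu$ of degree $\nu$. The coefficient of $i^\nu$ in $P_\nu(\mathbf z_{ij})$ is $P^*(\mathbf a+j\mathbf c)$. Taking the coefficients of $j^\nu$ and of $j$, we obtain on $\mathcal G$
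$$\|qP^*(\mathbf c)\|\lesssim\varepsilon^{2\nu},\qquad\|q\nabla P^*(\mathbf a)\cdot\mathbf c\|\lesssim\varepsilon^{\nu+1}.\tag{8}$$

By (N1), the first bound holds on a proportion $\delta^{O(1)}$ of the integer box in (4). Apply (Q2)(2), noting that translating the box does not change the coefficients of top degree. We get
$$P^*=P^*_0+P^*_1,$$
where both terms are homogeneous of degree $\nu$, $P^*_0$ is rational, and $P^*_1\lesssim\varepsilon^{2\nu}$ on $\mathcal C$.

As $\mathcal C$ contains the cube of radius $\varepsilon^4$, the coefficients of $P_1^*$ in the variables $(t,y)$ are $\lesssim\varepsilon^{-2\nu}$. Hence
$$\nabla P_1^*(\mathbf a)\cdot\mathbf c\lesssim\varepsilon^{-2\nu}\varepsilon^{2\nu-2}\varepsilon^3=\varepsilon.$$
This remains less than $1/2$ after multiplication by any of our denominators. So, on clearing the denominator of $P_0^*$, the second bound in (8) becomes an inequality between real numbers:
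$$\varepsilon^{2\nu+2}\,\partial_tP_1^*(\tilde{\mathbf a})\,\tilde{\mathbf c}_t+\varepsilon^{2\nu+1}\,\nabla_yP_1^*(\tilde{\mathbf a})\cdot\tilde{\mathbf c}_y\lesssim\varepsilon^{\nu+1}.$$
By (N2), $P_1^*=\lambda t^\nu+P_2^*$, where $\lambda\lesssim\varepsilon^{-\nu-1}$ and the coefficients of $P_2^*$ are $\lesssim\varepsilon^{-\nu}$. Modulo polynomials of degree less than $\nu$,
$$P_\nu(z)\equiv P_0^*(z)+P_2^*(z-z_0)+\lambda(t-t_0)^\nu.$$

Absorb the first term into $P_{\rm rat}$ and the second into $E$. Put $\tau'=(-1)^{\nu-1}\nu t_0^\nu\lambda$. Then $\tau'\operatorname{Log}$ has $\lambda(t-t_0)^\nu$ as its term of degree $\nu$, and its higher terms are $\lesssim1$ on $B$. Adding $\tau'$ to $\tau$ and adjusting $E$ completes the induction. ∎

## 5. The bilinear estimate

**Proposition 7.** *There is $r(d)$ such that the following holds for $\gamma\in C^{r(d)}$. Let $N=MK$ with $M,K\ge N^{1/20}$, let $J\subset(K,2K]$ be an interval, and let $|a_m|\le1$. Then, for every $A$,*
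$$S:=\sum_{M<m\le2M}\ \sum_{k\in J}a_m\mu(k)F_x(mk)\ll N\log^{-A}N.$$

*Proof.* **Step 1: factorizing $\alpha$.** A *decomposition of complexity $Y$* is a congruence
$$\alpha\equiv\beta+a/q+\mathsf A\theta\pmod{\mathbb Z^d}.$$
Here $|\beta|\le Y/N$, $a\in\mathbb Z^d$, $1\le q\le Y$, $\theta\in\mathbb R^D$, and $\mathsf A$ is an integer matrix with entries at most $Y$ in modulus.

Suppose that $\theta$ is not $R$-irrational. Then $j\cdot\theta=n+\zeta$ with $0<|j|\le R$, $n\in\mathbb Z$ and $|\zeta|<R/N$. We may assume $j_D>0$. Substitute
$$\theta_i=j_D\theta_i'\quad(i<D),\qquad\theta_D=\frac{n+\zeta}{j_D}-\sum_{i<D}j_i\theta_i'.$$
This gives a decomposition of dimension $D-1$ and complexity $2YR$.

Write $s(\rho)$ and $\sigma(\rho)<\rho$ for the parameters of §4. Define
$$\rho_0=\tfrac1{100},\qquad\rho_{D+1}=\sigma(\rho_D)/30,\qquad r(d)=d+2+\max_{D\le d}s(\rho_D).$$
Start with $\theta=\alpha$ and $D=d$. Lower the dimension whenever $\theta$ is not $N^{\rho_D}$-irrational. Inductively, the complexity in dimension $D$ is at most $N^{\sigma(\rho_D)/10}$, because $2N^{2\rho_D}\le N^{\sigma(\rho_{D-1})/10}$.

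When the process stops, we are in the setting of §4 with $\rho=\rho_D$ and complexity $Y=N^{\sigma/10}$. Replacing $q$ by a multiple, we arrange that $Y\le q\le2Y$. We may also assume $|J|\ge\varepsilon K$.

**Step 2: Taylor expansion along returns.** Put
$$g_1(x)=\sum_{\|j\cdot\alpha\|\ge N^{-3}}\frac{\hat g_0(j)\,e(j\cdot x)}{e(j\cdot\alpha)-1}.$$
This function is real, and $\|g_1\|_{C^{s+1}}\ll N^3$. For the omitted frequencies, $\sum_{0\le i<n}e(ij\cdot\alpha)=n+O(1/N)$ when $n\le5N$. So there is a real polynomial $p$ of degree at most 2 with
$$F_x(n)=e\big(p(n/N)+g_1(x+n\alpha)\big)+O(1/N)\qquad(n\le5N).$$

Let $X(t,y)=x+N\beta t+\mathsf Ay$. If $q\mid n$, then $x+n\alpha\equiv X(z(n,l))$ for every $l$.

Take a smooth partition of unity on $\mathbb R\times\mathbb T^D$ by translates $\psi_B$ of a rescaled bump. They are supported on cubes $B$ of radius $\varepsilon$, with centres $z_B=(t_B,y_B)$ on the grid of mesh $\varepsilon$. Lift each cube to $\mathbb R^{1+D}$. Only the $O(\varepsilon^{-D-1})$ cubes with $0.9\le t_B\le4.1$ will matter.

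Let $P_B$ be the degree $s$ Taylor polynomial of $p(t)+g_1(X(t,y))$ at $z_B$. The error on $B$ is $O(N^3(Y\varepsilon)^{s+1})=O(1/N)$. Form $W_B$ from $\psi_B$ and $P_B$ as in Proposition 6, and put $x_B=X(z_B)$.

By (1), for $q\mid n$, $0\le h<q$ and $N<n+h\le4N$,
$$F_x(n+h)=\sum_BW_B(n)F_{x_B}(h)+O(qY\varepsilon).$$
The error saves a power of $N$. Write $[n]\in[0,q)$ for the residue of $n$ mod $q$. It suffices to prove, for each $B$, that
$$S_B:=\sum_{m,k}a_m\mu(k)\,W_B(mk-[mk])\,F_{x_B}([mk])\ll\varepsilon^{D+1}N\log^{-A}N.\tag{9}$$

**Step 3: applying the inverse theorem.** Split $m$ and $k$ into residue classes mod $q$. If each of the $q^2$ resulting sums is less than $\delta\varepsilon^{D+1}N$ in modulus, then (9) follows.

Otherwise Proposition 6 applies to $W_B(\cdot-h_0)$ for some $0\le h_0<q$. This function is obtained by translating $\psi_B$ and $P_B$ by $z(h_0,0)$. We conclude that
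$$W_B(n)=e(\tau\log(n+h_0))\,\mathcal W(n,n/N,n\theta),\qquad|\tau|\le N^6,\tag{10}$$
where
$$\mathcal W(n,t,y)=\sum_l\psi_B(t,y-l)\,e\big(P_{\rm rat}(z(n+h_0,l))+\tilde E(t,y-l)\big).$$
Here $\tilde E$ is a translate of $E+\tau(\operatorname{Log}-\log)$, plus a constant. Its derivatives of any fixed order $j\ge1$ are $\lesssim\varepsilon^{-j}$ on $B$.

There is therefore a multiple $Q\lesssim1$ of $q$ such that:

* $\mathcal W$ is $Q$-periodic in $n$ and in each coordinate of $y$;
* its derivatives in $(t,y)$ of order at most $4d+2$ are $O(\varepsilon^{-O(1)})$;
* it vanishes unless $|t-t_B|\le\varepsilon$;
* its mean $\mathcal W_0(n,t)$ over $y$ is $O(\varepsilon^D)$.

**Step 4: the bound $|\tau|\le\varepsilon^{-O(1)}N$.** The lattice $q\mathcal L$ has covolume $q^{D+1}/N$ and covering radius $O(q/R)$. Hence
$$\Big|\sum_{q\mid n}F_x(n)\overline{W_B(n)}\Big|=\sum_{q\mid n,\ l}\psi_B(z(n,l))+O(1)\gg(\varepsilon/q)^{D+1}N.$$
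Insert (10), and expand $1_{q\mid n}\mathcal W$ in a Fourier series in $n\bmod Q$, $t\bmod5$ and $y\bmod Q$. For some $\xi$,
$$\Big|\sum_{N/2<n\le5N}F_x(n)\,e(\xi n-\tau\log(n+h_0))\Big|\ge\varepsilon^{O(1)}N.$$

Apply Lemma 1, with $H$ a sufficiently large power of $1/\varepsilon$. We obtain $1\le h\le\varepsilon^{-O(1)}$, a real $\xi'$ and an interval $I\subset[N/2,6N]$ with
$$\Big|\sum_{n\in I}e\big(\xi'n-\tau\log(1+h/n)\big)\Big|\ge\varepsilon^{O(1)}N.\tag{11}$$

Put $\Theta=|\tau|h/N\le N^6$; we may assume $\Theta\ge1$. For $i\ge2$, the $i$th derivative of the phase has size $\asymp\Theta N^{-i}$. If $\Theta\le N^{3/2}$, apply (Q4) with $i=2$. Otherwise apply it with the $i\in[3,7]$ for which $N^{-3/2}<\Theta N^{-i}\le N^{-1/2}$.

In both cases the sum in (11) is $O(N\Theta^{-1/2}+N^{1-1/300})$. Thus $\Theta\le\varepsilon^{-O(1)}$, which proves the bound on $\tau$.

**Step 5: reduction to Proposition 4.** Let $\Delta=\varepsilon^C$, with $C=C(d)$ large. Cut the ranges of $m$ and $k$ into intervals of lengths $\asymp\Delta M$ and $\asymp\Delta K$. On each resulting box, $mk=n_0+O(\Delta N)$ for some $n_0\asymp N$. Put $h=[mk]$. By (10) and Step 4,
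$$W_B(mk-h)=e\Big(\tau\log(mk)+\frac{\tau(h_0-h)}{n_0}\Big)\,\mathcal W\Big(mk-h,\frac{n_0}N,mk\theta-h\theta\Big)+O(\varepsilon^{D+2}).$$

Fix $m$ and $k$ mod $Q$. Then $h$ is fixed, and $\mathcal W$ is a tame function of $mk\theta$. Absorb $e(\tau\log m)$ and $e(\tau\log k)$ into the coefficients, and use Lemma 5 to replace $\mathcal W$ by $\mathcal W_0$. There are only $\varepsilon^{-O(1)}$ boxes and residue classes, so the total error is $O(\varepsilon^{D+2}N)$.

Now recombine the residue classes. Each box contributes $O(\varepsilon^D)$ times a sum of the form in Proposition 4, with $\Psi$ a constant multiple of
$$jq+h\longmapsto\varepsilon^{-D}\,\mathcal W_0(jq,n_0/N)\,F_{x_B}(h)\,e(-\tau h/n_0).$$
The size conditions of that proposition hold because $q\ge N^{\sigma/10}$, $|\tau|\le N^6\le K^{120}$, and $\eta$ is small.

Only boxes with $|n_0/N-t_B|\le\varepsilon$ contribute, and together they contain $O(\varepsilon N)$ pairs $(m,k)$. Proposition 4 now gives (9). ∎

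## 6. Proof of Theorem 2

Let $U=N^{1/20}$. Vaughan's identities are
$$\Lambda=\Lambda_{\le U}+\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*(\Lambda_{>U}*1),$$
$$\mu=2\mu_{\le U}-\mu_{\le U}*\mu_{\le U}*1+\mu_{>U}*(\mu_{>U}*1).$$
Let $\vartheta\in\{\Lambda,\mu\}$, and sum against $F_x(n)$ over $n\le X$, where $X\le N$.

The last term of either identity gives
$$\sum_{m,k>U,\ mk\le X}a_m\mu(k)F_x(mk),\qquad|a_m|\le d_2(m)\log N.$$
Split this sum dyadically. Subdivide the range of $m$ into $\log^{A'}N$ pieces, and on each piece freeze the cutoff $k\le X/m$. Proposition 7 then gives, for every $A'$,
$$\sum_{M<m\le2M}\Big|\sum_{K<k\le2K,\ mk\le X}\mu(k)F_x(mk)\Big|\ll MK\log^{-A'}N.$$
Cauchy–Schwarz and $\sum_{m\le2M}d_2(m)^2\ll M\log^3N$ dispose of the weights $a_m$.

The first term of either identity contributes $O(U)$. In the remaining terms, insert $1_{u\mid n}=u^{-1}\sum_{q\mid u}c_q(n)$. For every $A'$ we obtain
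$$\sum_{n\le X}\vartheta(n)F_x(n)=\sum_{q\le U^2}\sum_{n\le X}(A_q\log n+B_q)c_q(n)F_x(n)+O(N\log^{-A'}N).\tag{12}$$
The coefficients do not depend on $F_x$ or $X$, and satisfy $A_q,B_q\ll d_2(q)q^{-1}\log^2N$.

Put $c=1/(8d+24)$ and $Z_1=\log^BN$, with $B$ large. By Lemma 2 and partial summation, the terms with $q>Z_1$ contribute $O(NZ_1^{-c}\log^3N)$.

To evaluate the coefficients for $q\le Z_1$, apply (12) to the constant cocycle $\gamma=e(-1/q)$. Summing geometric series, the double sum on the right is
$$\sum_{n\le X}(A_q\log n+B_q)+O(N^{1/2}).$$
By Siegel–Walfisz, the left side is $\lambda_qX+O(N\log^{-A'}N)$. Here $\lambda_q=\mu(q)/\varphi(q)$ if $\vartheta=\Lambda$, and $\lambda_q=0$ if $\vartheta=\mu$.

Comparing $X=N$ with $X=N/2$ shows that $A_q$ and $B_q-\lambda_q$ are $O(\log^{1-A'}N)$. Taking $A'$ large, we get
$$\sum_{n\le N}\vartheta(n)F_x(n)=\sum_{q\le Z_1}\lambda_q\sum_{n\le N}c_q(n)F_x(n)+O(NZ_1^{-c}\log^3N).$$
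This proves the assertion for $\mu$. For $\Lambda$, Lemma 2 bounds the terms with $Z<q\le Z_1$ by $O(NZ^{-c})$. ∎

## 7. Proof of Theorem 1

**(a)** Let $w=(x_0,y_0)$, and let $\mathcal Y$ be the closure of $x_0+\mathbb Z\alpha$. The rotation on $\mathcal Y$ is uniquely ergodic, and its eigenvalues are the numbers $e(j\cdot\alpha)$ with $j\in\mathbb Z^d$.

Let $\mathcal E$ be the set of pairs $(f,\xi)$, with $f$ a character of $\mathbb X$ and $\xi\in\mathbb T$, for which
$$\gamma_f(x)\,u(x+\alpha)=e(\xi)\,u(x)\quad\text{a.e.}\tag{13}$$
has a measurable solution $u:\mathcal Y\to S^1$. This set is a group. Its projection to the character group $\mathbb Z^{d+d'}$ has finitely generated kernel, namely the eigenvalue group. So $\mathcal E$ is finitely generated. The rational $\xi$ that occur therefore form a finite group $q_0^{-1}\mathbb Z/\mathbb Z$.

Suppose that $(f,\xi)\notin\mathcal E$. Let $V$ be the unitary operator $Vu=e(-\xi)\gamma_f\,u(\cdot+\alpha)$ on $L^2(\mathcal Y)$. A nonzero fixed vector would have constant modulus by ergodicity, so there is none. By (1) and unique ergodicity, for every $H$,
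$$\limsup_{N\to\infty}\ \sup_{x\in\mathcal Y}\Big|\frac1N\sum_{n\le N}F_x(n)e(-n\xi)\Big|\le\Big\|\frac1H\sum_{0\le h<H}V^h1\Big\|_{L^1(\mathcal Y)}.$$
The right side tends to 0 as $H\to\infty$, by the mean ergodic theorem.

Thus each term with $q\nmid q_0$ in Theorem 2 is $o(N)$. Moreover,
$$\sum_{q\mid q_0}\frac{\mu(q)}{\varphi(q)}c_q(n)=\frac{q_0}{\varphi(q_0)}1_{(n,q_0)=1}.$$
Let $N\to\infty$ and then $Z\to\infty$, and discard the higher prime powers. This proves (a) for characters, and hence for continuous $f$ by approximation. The convergence is uniform on $\mathcal Y\times\mathbb T^{d'}$.

**(b)** Here Haar measure is ergodic and $\mathcal Y=\mathbb T^d$. Suppose that (13) holds with $\xi$ rational. Then $(uf)^{q_0}$ is $T$-invariant, hence constant, so $f$ does not depend on $y$. Thus $e(\xi)$ is an eigenvalue of an ergodic rotation of $\mathbb T^d$, which forces $\xi=0$. So $q_0=1$, and (b) follows from the uniform form of (a).

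**(c)** Since $\mathbb X$ is connected, $T^{q_0}$ is minimal. Let $f\ge0$ be continuous, nonzero and supported in the given open set. The integers $n\equiv1\pmod{q_0}$ with $f(T^nw)>\frac12\max f$ have bounded gaps. By (a), $\sum_{p\le N}f(T^pw)\log p\gg N$ for large $N$.

**(d)** In Furstenberg's example [Fu], $T$ is minimal and $g=u(\cdot+\alpha)-u$ for a measurable real function $u$. Hence only $\xi\in\mathbb Z\alpha$ occur in (13), and $q_0=1$.

If all prime averages converged, then by (a) all Birkhoff averages would converge everywhere. Each limit would be an invariant function of Baire class 1. It would have a point of continuity, and so would be constant by minimality. Then $T$ would be uniquely ergodic, contradicting the invariance of $e(y-u(x))$. ∎

## References

[BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Math. USSR Izv. 7 (1973).

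[F] A. de Faveri, *Möbius disjointness for $C^{1+\varepsilon}$ skew products*, arXiv:2002.01076.

[Fu] H. Furstenberg, *Strict ergodicity and transformation of the torus*, Amer. J. Math. 83 (1961).

[GT1] B. Green, T. Tao, *Quadratic uniformity of the Möbius function*, Ann. Inst. Fourier 58 (2008).

[GT2] B. Green, T. Tao, *The Möbius function is strongly orthogonal to nilsequences*, Ann. of Math. 175 (2012).

[GT3] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).

[GT4] B. Green, T. Tao, *On the quantitative distribution of polynomial nilsequences – erratum*, arXiv:1311.6170.

[HLM] S. He, Q. Liu, J. Ma, *Möbius disjointness conjecture for Furstenberg's flow on $\mathbb T^\omega$ in short intervals*, arXiv:2604.16840.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[K] A. Kanigowski, *Prime orbits for some smooth flows on $\mathbb T^2$*, arXiv:2005.09403.

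[KLR] A. Kanigowski, M. Lemańczyk, M. Radziwiłł, *Prime number theorem for analytic skew products*, Ann. of Math. 199 (2024). The questions are cited from arXiv:2004.01125.

[LS] J. Liu, P. Sarnak, *The Möbius function and distal flows*, arXiv:1303.4957.

[MS] K. Matomäki, X. Shao, *Discorrelation between primes in short intervals and polynomial phases*, IMRN (2021); arXiv:1902.04708.

[T] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.

[W] Z. Wang, *Möbius disjointness for analytic skew products*, arXiv:1509.03183.
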